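# Entropy and maximal measures of one-dimensional correspondences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study piecewise monotone multi-maps of the interval and holomorphic correspondences on compact Riemann surfaces. For both we show that the entropy of a diffuse ergodic measure is the larger of its forward and backward branching entropies. On the interval this extends Hofbauer's theory to multi-maps, with no Markov, expansion, smoothness or non-crossing assumption. On Riemann surfaces it extends the Gromov–Lyubich–Mañé theorem to every reduced correspondence without an invariant probability measure. It also proves the equidistribution of repelling and attracting periodic points predicted by Dinh, Kaufmann and Wu.

## 1. Introduction

Let $S$ be a compact metric space. A closed set $G\subset S\times S$ is the graph of a multi-map, or correspondence. Its trajectory space is
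$$X=\{(x_n)_{n\in\mathbb Z}:(x_n,x_{n+1})\in G\text{ for all }n\},$$
with the shift $\sigma$. This is the natural extension of the one-sided trajectory space. We write $h$ for its topological entropy. Measures on trajectory spaces are invariant probability measures, and MME means measure of maximal entropy. We consider two classes.

**(R) Piecewise monotone multi-maps.** Here $S=[0,1]$, and $G$ is a finite union of points, horizontal and vertical segments, and graphs of homeomorphisms $f_b$ ($b\in\mathcal B$) between nondegenerate closed intervals. We call the $f_b$ *branches*. We assume that the graphs of distinct branches meet in finitely many points, and that $h<\infty$. Every compact semialgebraic curve of finite entropy in the square is an example.

**(C) Holomorphic correspondences.** Here $S$ is a compact connected Riemann surface, and $G$ is a reduced complex curve containing no fibre of the projections $\pi_0,\pi_1$. A generic point has $d^+$ successors and $d^-$ predecessors.

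### Previous results

Kelly and McGoff [KM], sharpening [AK], proved that certain multi-maps of type (R) are entropy conjugate to shifts of finite type. They assume a finite Markov partition, no crossings, and the existence of "coding" and "avoiding" words.

For single-valued piecewise monotone maps of positive entropy, Hofbauer [Ho] needed no such assumptions to obtain a countable Markov model and finitely many ergodic MMEs. The methods of Buzzi [Bu2] and Baladi–Ruelle [BR] reach overlapping branches when the forward trees, or the backward trees, of all points grow at a rate below the entropy. For random compositions of globally defined circle maps one has instead the invariance principle [Le, Mal].

A rational map of degree $d\ge2$ has entropy $\log d$ and a unique MME [Gr, Ly, Ma]. For type (C), Dinh and Sibony [DS2] proved $h\le\log\max(d^+,d^-)$. Equality was known for special families [BS, MP], and uniqueness under expansion hypotheses [LLZ, SS].

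When $d^+=d^-$, Dinh, Kaufmann and Wu [DKW] constructed two canonical measures for "non-weakly modular" correspondences. They predicted that half of the periodic points are repelling and half attracting, equidistributed according to these two measures. Luo [Luo] proved equidistribution results for the graphs of the iterates.

Li, Li and Zhang [LLZ] conjectured that the pressure of a correspondence can be computed using Markov chains alone. They proved this for forward expansive correspondences and for one non-expansive family.

### Results

Call an ergodic measure *atomic* if the law of $x_0$ has an atom, and *diffuse* otherwise. For diffuse $\mu$, almost every point has finitely many successors and predecessors. Define the *branching entropies*
$$h^+(\mu)=H_\mu(x_1\mid x_0,x_{-1},\dots),\qquad h^-(\mu)=H_\mu(x_{-1}\mid x_0,x_1,\dots).$$

**Theorem A.** *Let $G$ be of type (R) or (C). Every diffuse ergodic measure satisfies*
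$$h(\mu)=\max\{h^+(\mu),h^-(\mu)\}.$$
*For every continuous $\varphi:G\to\mathbb R$, the pressure of $\varphi(x_0,x_1)$ is the supremum of $h(\mu)+\int\varphi\,d\mu$ over stationary Markov chains, and every ergodic equilibrium state is a Markov chain.*

This proves the conjecture of [LLZ] for both classes.

Call an ergodic measure *expanding* if $h^->h^+$, *contracting* if $h^-<h^+$, and *balanced* if $h^-=h^+$. The difference $h^--h^+$ replaces the Lyapunov exponent. A *horseshoe of entropy* $\frac1n\log M$ is a compact $\sigma^n$-invariant set that factors onto the full $M$-shift. *Bernoulli up to a period* means isomorphic to the product of a Bernoulli shift and a finite cycle.

**Theorem B.** *Let $G$ be any piecewise monotone multi-map.*

1. *If $\mu$ is expanding or contracting, then $X$ has horseshoes of entropy above $h(\mu)-\varepsilon$ for every $\varepsilon>0$, and $\limsup\frac1n\log\#\mathrm{Fix}(\sigma^n)\ge h(\mu)$.*
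2. *There are at most countably many expanding or contracting MMEs, and each is Bernoulli up to a period.*
3. *Suppose that the images of each nondegenerate interval under compositions of branches cover all but countably many points. Then there is at most one expanding MME. The same holds for inverse branches and contracting MMEs.*

For the next theorem we separate the branches at their crossings. Let $P_0$ be a finite set containing $0$, $1$, and both coordinates of every isolated point of $G$, every endpoint of a segment or branch, and every intersection of two branches. Fix a countable dense set $W\supset P_0$ invariant under all $f_b^{\pm1}$.

Replace each $x\in W$ by two points $x^-<x^+$, keeping only $0^+$ and $1^-$ at the ends. This gives an ordered Cantor set $\hat I$ on which the branches act. Put
$$\hat X=\{(x_n,b_n)_{n\in\mathbb Z}\in(\hat I\times\mathcal B)^{\mathbb Z}:x_{n+1}=f_{b_n}(x_n)\}.$$
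This is a variant of the joint system of [KM]. On $\hat X$ set
$$h^+=H(b_0\mid x_0,b_{-1},b_{-2},\dots),\qquad h^-=H(b_{-1}\mid x_0,b_0,b_1,\dots).$$

Two systems of entropy $h$ are *entropy conjugate* [Bu1] if, for some $h'<h$, they have Borel conjugate invariant subsets carrying all their ergodic measures of entropy above $h'$.

**Theorem C.** *Let $G$ be a piecewise monotone multi-map with $h>0$. Assume:*

**(H)** *Every balanced ergodic measure on $\hat X$ has entropy less than $h$.*

*Then $X$ is entropy conjugate to a finite disjoint union of irreducible countable Markov shifts. It has a finite, nonzero number of ergodic MMEs, each Bernoulli up to a period.*

For a single-valued map $h^+=0$ on $\hat X$, so (H) is Hofbauer's hypothesis $h>0$. Without (H), each conclusion can fail (§5). The hypothesis holds generically, and in the Markov case its failure is rigid.

**Proposition D.** *Let $h>0$. Then (H) holds in each of the following cases.*

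1. *$h>\log k$, where no point lies in more than $k$ open domains of branches, or no point lies in more than $k$ open ranges.*
2. *The tuple of branches lies in a certain open dense set, for the Hausdorff metric on their graphs.*
3. *The multi-map is Markov, with crossings allowed, and no maximal-entropy component of its transition graph preserves a family of probability measures (see §5).*

In class (C), call a probability measure $m$ on $S$ *invariant* if $\pi_0^*m=\pi_1^*m$ on $G$, where pull-backs count multiplicities. There is no such measure if $d^+\ne d^-$, by comparing masses. There is none if $G$ is non-weakly modular, which means that $\pi_0^*m\neq\pi_1^*m'$ for all probability measures $m,m'$.

**Theorem E.** *Let $G$ be a holomorphic correspondence with no invariant probability measure, and let $d=\max(d^+,d^-)$.*

1. *We have $h=\log d$. There is exactly one ergodic MME if $d^+\ne d^-$, and there are exactly two if $d^+=d^-$. They are mixing.*
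2. *If $d^-=d$, one of them is the Markov chain that chooses a predecessor uniformly. Its marginal $\nu_{\exp}$ is the limit of the normalized pull-backs of an area form. If $d^+=d$, one is the analogous forward chain, with marginal $\nu_{\rm con}$.*
3. *If $d^+=d^-$, the $n$-th iterate has $(2+o(1))d^n$ isolated fixed points, counted with multiplicity. The counting measures of the repelling and attracting ones satisfy*
$$d^{-n}\mathrm{Rep}_n\to\nu_{\exp},\qquad d^{-n}\mathrm{Att}_n\to\nu_{\rm con}.$$

Part 3 is the prediction of [DKW], for reduced graphs and under a weaker hypothesis.

**Method and scope.** The arguments of Hofbauer, Gromov and Lyubich all use the fact that a point has one forward orbit. We replace this by a weighted count: from *every* point there are at most about $e^{nh^+(\mu)}$ trajectories with the statistics of $\mu$.

We do not classify balanced measures. Also, Theorem C does not formally contain the theorem of [KM], which in its class gives a one-sided conjugacy with a finite graph.

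## 2. Preliminaries

### Markov shifts

A Markov shift $\Sigma$ is the space of bi-infinite paths in a countable directed graph. Its entropy $h(\Sigma)$ is the supremum of the entropies of its measures. Suppose it is irreducible, of finite entropy and period $\tau$, and let $Z_n$ count the loops of length $n$ at a vertex $\alpha$. We use four classical facts [GS, Ru, BuS].

* **(M1)** $\frac1n\log Z_n\to h(\Sigma)$ along multiples of $\tau$.
* **(M2)** There is at most one MME $\nu$. It is Bernoulli up to a period and gives each loop of length $n$ at $\alpha$ mass $\nu[\alpha]e^{-nh(\Sigma)}$. The total mass of these loops tends to $\tau\nu[\alpha]^2>0$ along multiples of $\tau$.
* **(M3)** If there is no MME, there are ergodic $\nu_k$ with $h(\nu_k)\to h(\Sigma)$ whose mass on each finite set of vertices tends to $0$.
* **(M4)** For a bounded potential of two consecutive coordinates, the supremum of $h(\nu)+\int\varphi\,d\nu$ is approached by Markov measures, and any maximizer is Markov.

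For $z\in S$, let $Q_z$ be the set of points lying on loops of $G$ through $z$. There are finitely many such loops of each length, because $M$ loops of length $n$ give entropy at least $\frac1n\log M$. So $X_z=X\cap Q_z^{\mathbb Z}$ is an irreducible Markov shift, or is empty. It carries every ergodic measure with an atom at $z$. Any two of the sets $X_z$ are equal or disjoint.

### Branching entropies

Consider $\hat X$, or $X$ of type (C). Write $e_n$ for the $n$-th step, which is $(x_n,b_n)$ or $(x_n,x_{n+1})$ respectively. The chain rule gives
$$h^+=\lim_n\tfrac1nH(e_0,\dots,e_{n-1}\mid x_0),\qquad h^-=\lim_n\tfrac1nH(e_0,\dots,e_{n-1}\mid x_n),\tag{1}$$
and both limits are infima. Reversing time exchanges $h^+$ and $h^-$.

**Lemma 1.** *In these systems $h(\mu)\ge\max(h^+,h^-)$ for every measure. Atomic ergodic measures satisfy $h(\mu)=h^+=h^-$.*

*Proof.* Let $\xi$ be a finite Borel partition of the steps, so fine that a step is determined by its class and either endpoint. Put $w_n=(\xi(e_0),\dots,\xi(e_{n-1}))$. Then $h^+=\lim\frac1nH(w_n\mid x_0)$, while $h(\mu)=\sup_\xi\lim\frac1nH(w_n)$. This gives $h(\mu)\ge h^+$.

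If $\mu$ is atomic and ergodic, then $x_0$ almost surely lies in a countable set. For finite $E$,
$$H(w_n)-H(w_n\mid x_0)\le\log(\#E+1)+n\,\mu(x_0\notin E)\log\#\xi .$$
So the left side is $o(n)$, and $h(\mu)=h^+$. The same arguments apply to $h^-$. ∎

For type (R), let $\pi:\hat X\to X$ be the projection. In a trajectory avoiding $P_0$, each step lies in the interior of exactly one branch. Such a trajectory has one or two preimages, and exactly one if it avoids $W$. This has two consequences.

* The map $\pi$ identifies the measures with non-atomic marginal on $\hat X$ and on $X$, preserving $h(\mu)$ and $h^\pm(\mu)$.
* An ergodic measure on $X$ that does not charge $\{x_0\in P_0\}$ lifts to an ergodic measure on $\hat X$ of the same entropy.

## 3. Symbolic dynamics on the interval

In §§3–5, an *interval of* $\hat I$ means a clopen set $[c^+,d^-]$ with $c<d$ in $W$. Branches are monotone homeomorphisms between such intervals.

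A finite set $P$ with $P_0\subset P\subset W$ cuts $\hat I$ into intervals called *cells*. A *letter* is a triple $a=(C,b,C')$, where $C,C'$ are cells and $C\cap f_b^{-1}C'\ne\emptyset$. Let $f_a$ be the restriction of $f_b$ to this set, and let $\mathcal A$ be the set of letters.

For a word $w=a_1\cdots a_n$, write $f_w=f_{a_n}\circ\dots\circ f_{a_1}:D(w)\to R(w)$. The word is *admissible* if $D(w)\neq\emptyset$. In that case $D(w)$ and $R(w)$ are intervals.

Each point of $\hat X$ has an itinerary $(a_n)\in\mathcal A^{\mathbb Z}$. Let $h_P(\mu)$ be the entropy of this process. It increases to $h(\mu)$ as $P$ increases to $W$. Put
$$H^+_{P,N}(\mu)=\tfrac1NH_\mu(b_0,\dots,b_{N-1}\mid\text{cell of }x_0),$$
and define $H^-_{P,N}$ by reversing time. These functions are continuous in $\mu$ and decrease as $P$ grows. By (1), $\inf_{P,N}H^\pm_{P,N}=h^\pm$.

### Weights

Fix an ergodic $\mu$, $P$ and $N$. A word of length $N$ specifies an initial cell $C$ and $N$ branches. Give it the weight $p$ equal to the $\mu$-probability of these branches given $x_0\in C$. On null cells use any probability vector.

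For a general word $w$, let $q(w)$ be the product of $p^{1/N}$ over all occurrences of subwords of length $N$. Then $q(vw)\le q(v)q(w)\le1$. By the ergodic theorem,
$$-\tfrac1n\log q(a_0\cdots a_{n-1})\to H^+_{P,N}(\mu)\quad\text{almost surely.}\tag{2}$$
Moreover, for every $z\in\hat I$ and every $n$,
$$\sum_{|w|=n,\ z\in D(w)}q(w)\le K:=(\#\mathcal B)^{2N}.\tag{3}$$

To see this, let $q_j$ be the product of $p$ over the subwords starting at positions congruent to $j$ modulo $N$. Then $q=\prod_jq_j^{1/N}\le\frac1N\sum_jq_j$. Given $z$, a word is determined by its branches. Sum $q_j$ block by block from the right. Each full block contributes at most $1$, and fewer than $2N$ letters lie outside the full blocks.

### The diagram

We use Buzzi's version [Bu2] of Hofbauer's diagram. For admissible $w$, let $s(w)$ be its shortest nonempty suffix with the same range. Call $w$ *significant* if $s(w)=w$. Since $R(wa)=f_a(R(w)\cap D(a))$, we have $s(s(w)a)=s(wa)$.

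Suppose $aw$ is significant and $w$ is nonempty. Then $D(w)$ meets $R(a)$ without being contained in it, so $D(w)$ contains an endpoint of $R(a)$. By (3),
$$\sum_{w\text{ significant},\ |w|=n}q(w)\le2K\#\mathcal A\qquad(n\ge2).\tag{4}$$

The graph $\mathcal D_P$ has the significant words as vertices. It has an arrow $\alpha\to s(\alpha a)$, labelled $a$, whenever $\alpha a$ is admissible.

A bi-infinite path $\alpha_{n+1}=s(\alpha_na_n)$ is determined by its labels. Indeed, $\alpha_n=s(\alpha_{n-k}a_{n-k}\cdots a_{n-1})$ for all $k$, so $\alpha_n$ is a suffix of $\cdots a_{n-2}a_{n-1}$. Applying this also to $\alpha_{n-k}$ shows that $\alpha_n=s(a_{n-k}\cdots a_{n-1})$ for all large $k$.

For an itinerary put
$$\ell_n=\sup_k|s(a_{n-k}\cdots a_{n-1})|\in\mathbb N\cup\{\infty\}.$$
The lengths here are nondecreasing in $k$, and $\ell_{n+1}\le\ell_n+1$. The itinerary labels a path exactly when all $\ell_n$ are finite. By compactness, the label sequence of every path is an itinerary.

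Let $Y_P^+\subset\hat X$ be the invariant Borel set of trajectories such that, for every $n$:

* $\ell_n<\infty$;
* $\bigcap_kD(a_n\cdots a_{n+k})$ contains no point over $W$.

Since $W$ is dense, this intersection is then $\{x_n\}$. So $Y_P^+$ embeds, by equivariant Borel injections, both in $X$ and in the Markov shift of $\mathcal D_P$.

Define $Y_P^-$ by reversing time. The set $\bigcap_kR(a_{-k}\cdots a_{-1})$ is an interval on $Y_P^+$ and a single point on $Y_P^-$. Hence
$$Y_P^+\cap Y_P^-=\emptyset.\tag{5}$$

**Lemma 2.** *Given $P$, $N$ and $\delta>0$, there is $L$ with the following property. If $\mu$ is ergodic on $\hat X$ and $h_P(\mu)\ge H^+_{P,N}(\mu)+2\delta$, then $\mu(Y_P^+)=1$ and*
$$\mu(\ell_0\le L)\ge\delta/\log(2\#\mathcal A).$$

*Proof.* If functions $\rho_n\ge0$ on $\mathcal A^n$ have bounded total mass, then almost surely
$$\liminf_n-\tfrac1n\log\rho_n(a_0\cdots a_{n-1})\ge h_P(\mu).\tag{6}$$
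Indeed, the words with $\rho_n(w)\ge n^2\mu[w]$ have total measure $O(n^{-2})$. So (6) follows from the Borel–Cantelli lemma and the Shannon–McMillan–Breiman theorem.

Fix $z$ and take $\rho_n(w)=q(w)1_{\{z\in D(w)\}}$. By (2), (3) and (6), the event $z\in\bigcap_kD(a_0\cdots a_k)$ is null. As $W$ is countable, the second condition in the definition of $Y_P^+$ holds almost surely.

Choose $L\ge1$ with $2K\#\mathcal A\sum_{n>L}e^{-\delta n}\le\frac12$. Give each letter the weight $1/(2\#\mathcal A)$, and each significant word $w$ of length greater than $L$ the weight $q(w)e^{-\delta|w|}$. By (4), the total weight is at most $1$.

Parse an admissible word from the right as follows. If the remaining word is $v$, remove $s(v)$ when $|s(v)|>L$, and remove one letter otherwise. Let $\rho_n$ be the product of the weights of the pieces, and $0$ on inadmissible words. By induction on $n$, $\rho_n$ has total mass at most $1$.

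If the parsing of $a_0\cdots a_{n-1}$ removes $t_n$ single letters, then
$$-\log\rho_n\le-\log q(a_0\cdots a_{n-1})+\delta n+t_n\log(2\#\mathcal A).$$
For each $k$ we have $t_n\le k+\#\{1\le t\le n:|s(a_{t-k}\cdots a_{t-1})|\le L\}$. Applying the ergodic theorem and letting $k\to\infty$ gives $\limsup t_n/n\le\mu(\ell_0\le L)$. Now (2) and (6) yield
$$h_P(\mu)\le H^+_{P,N}(\mu)+\delta+\mu(\ell_0\le L)\log(2\#\mathcal A).$$
This is the stated bound. By ergodicity and $\ell_{n+1}\le\ell_n+1$, all $\ell_n$ are almost surely finite. ∎

**Proposition 3.** *Every ergodic measure on $\hat X$ satisfies $h(\mu)=\max(h^+,h^-)$. This number also equals the entropy of the process $(b_n)$, and equals $h_P(\mu)$ for every $P$.*

*Proof.* Suppose $h(\mu)>\max(h^+,h^-)$. For large $P$, Lemma 2 then applies in both directions of time, which contradicts (5). With Lemma 1 this proves the formula. By (1), the entropy of $(b_n)$ is at least $\max(h^+,h^-)$. It is also at most $h_P(\mu)\le h(\mu)$. ∎

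This proves the formula of Theorem A for type (R).

## 4. Horseshoes and the proof of Theorem B

A word $w$ is a *return* to an interval $J$ if $J\subset R(w)$ and $f_w^{-1}(J)\subset J$. The return is *strict* if $f_w^{-1}(J)$ contains no endpoint of $J$. If $u$ is a strict return and $w$ is a return, then $uw$ is a strict return.

The next lemma shows that crossings cause no loss of entropy for strict returns.

**Lemma 4.** *If $J$ has $M$ distinct strict returns of length $n$, then $X$ has a horseshoe of entropy $\frac1n\log M$, and $\#\mathrm{Fix}(\sigma^n)\ge M$. In particular $M\le e^{nh}$.*

*Proof.* Let $\Lambda\subset\hat X$ consist of the trajectories that lie in $J$ at all times in $n\mathbb Z$ and follow one of the $M$ words between consecutive such times. It is compact and $\sigma^n$-invariant. By nested intervals, every sequence of the words occurs.

No trajectory in $\Lambda$ passes over $P$. Suppose that $x_t$ does, with $0\le t<n$. Then $x_t$ is an endpoint of its cell, and hence of the subinterval $f_{a_t\cdots a_{n-1}}^{-1}(J)$. So $x_n$ is an endpoint of $J$, which contradicts the strictness of the next return.

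Thus on $\Lambda$ the projection $\pi$ determines the itinerary, and $\pi(\Lambda)$ is a horseshoe.

Each $f_w^{-1}$ induces a continuous self-map of the real interval below $J$, which has a fixed point. The one or two points of $J$ above it are permuted by $f_w^{-1}$. This gives a fixed point of $\sigma^n$ in $\pi(\Lambda)$ with itinerary $\cdots www\cdots$. Distinct words give distinct fixed points. ∎

**Lemma 5.** *Let $\mu$ be ergodic with $\mu(Y_P^+)=1$, and let $\Sigma$ be the irreducible component of the Markov shift of $\mathcal D_P$ carrying its image. Then $X$ has horseshoes with entropies tending to $h(\Sigma)$, and $\limsup\frac1n\log\#\mathrm{Fix}(\sigma^n)\ge h(\Sigma)$. In particular $h(\mu)\le h(\Sigma)\le h$.*

*Proof.* Let $\alpha$ be a vertex of positive measure and put $J=R(\alpha)$. The label $w$ of a loop at $\alpha$ satisfies $f_w(J\cap D(w))=J$, so it is a return to $J$. Distinct loops have distinct labels.

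A typical trajectory starting at $\alpha$ returns there infinitely often, and its domains $D(a_0\cdots a_k)$ eventually omit both endpoints of $J$. So some loop $u$ is a strict return. The words $uw$ give $Z_n$ strict returns of length $n+|u|$. Apply Lemma 4 and (M1). ∎

*Proof of Theorem B.* Reversing time if necessary, we consider only expanding measures. Such a measure has $h(\mu)>h^+(\mu)$, so Lemma 2 applies for all large $P$. Lemma 5 gives part 1.

If $\mu$ is an MME, Lemma 5 shows that its image is the MME of $\Sigma$. There are countably many pairs $(P,\Sigma)$, so (M2) gives part 2.

For part 3, let $\mu\ne\mu'$ be expanding MMEs. Take $P$ so large that both are carried by $Y_P^+$ and some word $g$ has different frequencies $\theta\ne\theta'$ for them. Take $\alpha,J,u$ for $\mu$, and $\alpha',J'$ for $\mu'$, as in Lemma 5.

By hypothesis, a $\mu'$-typical point at $\alpha'$ lies in $f_v(J\cap D(v))$ for some word $v$. This set is open and the forward domains of the point shrink to it. So the set contains $f_t^{-1}(J')$ for some loop $t$ at $\alpha'$. The word $c=vt$ then satisfies $J'\subset R(c)$ and $f_c^{-1}(J')\subset J$. Exchanging the roles of the measures gives a word $c'$. For all loops $w$ at $\alpha$ and $w'$ at $\alpha'$, the word
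$$u\,w\,c\,w'c'$$
is a strict return to $J$.

By (M2) and the ergodic theorem, there is $\kappa>0$ with the following property. For every $\varepsilon>0$ and all large common multiples $m$ of the two periods, at least $\kappa e^{mh}$ loops of length $m$ at $\alpha$ contain $g$ with frequency within $\varepsilon$ of $\theta$. The same holds for $\alpha'$ and $\theta'$.

Fix $M$, take $\varepsilon<|\theta-\theta'|/(3M+3)$, and use such loops with $|w|=jm$ and $|w'|=(M+1-j)m$, where $1\le j\le M$. For large $m$, the number of occurrences of $g$ determines $j$. We therefore obtain at least $M\kappa^2e^{(M+1)mh}$ distinct strict returns of length $(M+1)m+|ucc'|$. Lemma 4 gives $M\kappa^2\le e^{|ucc'|h}$ for every $M$, which is impossible. ∎

## 5. Entropy conjugacy

### Proof of Theorem C

**Step 1: a uniform gap.** The functions $h^\pm$ on the measures of $\hat X$ are upper semicontinuous, being infima of continuous functions. They are affine by (1), since conditional entropy is affine up to an error of at most $\log2$.

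Hence $h^++h^-$ attains its maximum at an ergodic measure $\mu$, unless $\hat X$ is empty, in which case this step is vacuous. If $\mu$ is balanced, the maximum is $2h(\mu)<2h$ by (H). Otherwise $\mu$ is diffuse by Lemma 1, and the maximum is less than $2h(\mu)\le2h$. So for some $\delta>0$,
$$h^++h^-<2h-8\delta\quad\text{for all measures on }\hat X.\tag{7}$$
The same alternative shows that $h(\hat X)\le h$.

By compactness, there are $P$ and $N_0$ such that every measure satisfies $H^+_{P,N}+H^-_{P,N'}<2h-8\delta$ for some $N,N'\le N_0$. One of the two terms is then less than $h-4\delta$.

Call an ergodic measure *large* if its entropy exceeds $h-2\delta$. By Proposition 3 and Lemma 2, every large measure on $\hat X$ is carried by $Y_P^+$ or $Y_P^-$. Its image charges a fixed finite set of vertices of the corresponding diagram. So only finitely many irreducible components $\Sigma_1,\dots,\Sigma_r$ of the two diagrams carry such images. By Lemma 5 they have entropy at most $h$.

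**Step 2: the conjugacy.** Let $\Sigma$ be the disjoint union of the $\Sigma_i$ and the distinct nonempty $X_z$ with $z\in P_0$. Let $X'\subset X$ consist of two parts:

* the trajectories in these $X_z$ that visit $P_0$;
* the projections of the points of $Y_P^\pm$ whose paths lie in some $\Sigma_i$.

By (5), and because $Y_P^\pm$ avoid $W$, we obtain an equivariant Borel injection $X'\to\Sigma$.

A large measure on $X$ either charges $P_0$ or lifts to a large measure on $\hat X$. In both cases it is carried by $X'$.

Conversely, let $\nu$ be a large measure on $\Sigma$. If it lies on some $X_z$, it charges $P_0$. Otherwise it would lift to an atomic, hence balanced, measure on $\hat X$, contradicting (7).

Suppose instead that $\nu$ lies on some $\Sigma_i$, say in the forward diagram. Its label process has the same entropy and is the itinerary process of an ergodic measure $\mu$ on $\hat X$. Thus $\mu$ is large. Since $\ell_0<\infty$ almost surely, $\mu$ is not carried by $Y_P^-$. So it is carried by $Y_P^+$, and $\nu$ is its image.

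This proves the entropy conjugacy. Finiteness and the Bernoulli property follow from (M2).

**Step 3: existence.** Entropy on $\hat X$ equals $h_P$, so it is upper semicontinuous. If $h(\hat X)=h$, there is therefore an ergodic measure of entropy $h$ on $\hat X$. By (H) and Lemma 1 it is diffuse, so it gives an MME of $X$.

Now suppose $h(\hat X)<c<h$, with $c>0$. Then $h(X_z)=h$ for some $z\in P_0$. Consider the *excursions* in $Q_z$, meaning the paths $x_0,\dots,x_n$ that meet $P_0$ exactly at their two ends. We claim there are at most $Ce^{cn}$ of length $n$.

For $n\ge2$, an excursion cannot both start on a vertical segment and end on a horizontal one. If it did, perturbing $x_1$ would give infinitely many loops of one length at $z$. So $x_1$ or $x_{n-1}$ lies in the finite set $\bigcup_bf_b^{\pm1}(P_0)$. The remaining interior points are then determined by an admissible word of length $n-2$. Admissibility passes to subwords, so the number of admissible words grows at the entropy of the subshift they define. That subshift is a factor of $\hat X$, and the claim follows.

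Let $\nu$ be ergodic on $X_z$ and put $\eta=\nu(x_0\in P_0)$. If $\eta=0$, then $h(\nu)\le c$. If $\eta>0$, the excursion length has mean $1/\eta$, and so has entropy at most $1+\log(1/\eta)$. Abramov's formula gives
$$h(\nu)\le c+\eta\bigl(\log C+1+\log(1/\eta)\bigr).$$
So no sequence as in (M3) exists, and $X_z$ has an MME. ∎

### Proof of Proposition D

(1) Either $h^+\le\log k$ for all measures on $\hat X$, or $h^-\le\log k$ for all of them. By Proposition 3, balanced measures have entropy at most $\log k$.

(2) Consider the tuples for which there are open sets $U_b,V_b$, all pairwise disjoint, with
$$\operatorname{graph}f_b\subset(U_b\times[0,1])\cup([0,1]\times V_b).$$
This condition is open. To see that it is dense, approximate the graphs by staircases whose vertical and horizontal steps all lie at different coordinates. Then tilt the steps slightly to obtain strictly monotone polygonal arcs in general position.

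Put $U=\bigcup U_b$. If $x_n\notin U$, then $x_{n+1}\in V_{b_n}$, so $x_{n+1}\notin U$. An ergodic measure therefore stays outside $U$ or stays inside it. In the first case $x_{n+1}$ determines $b_n$, so $h^-=0$. In the second, $x_n\in U_{b_n}$, so $h^+=0$. Hence balanced measures have zero entropy.

(3) *Markov* means that there is a partition into closed intervals $I_i$ such that each branch maps some $I_i$ onto a union of them. We take $W$ to contain their endpoints.

The transition graph $\Gamma$ has an edge $e:i\to j$ for each branch $f_b$ with domain $I_i$ and range containing $I_j$. Put $g_e=f_b^{-1}|_{I_j}$. A component *preserves a family of probability measures* if there are probability measures $m_i$ on its intervals with $(g_e)_*m_j=m_i$ for all its edges.

The system $\hat X$ factors onto the edge shift of $\Gamma$, and this factor preserves entropy by Proposition 3. Suppose (H) fails, so that $h(\hat X)\ge h$. Then some ergodic MME $\mu$ of $\hat X$ is balanced. This is immediate if $h(\hat X)=h$. If $h(\hat X)>h$, every ergodic MME of $\hat X$ is atomic.

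The edge process $e_n:i_n\to i_{n+1}$ of $\mu$ is the Parry measure of a maximal-entropy component. Hence
$$h(\Gamma)=h^+(\mu)\le H(e_0\mid x_0)\le H(e_0\mid i_0)=h(\Gamma).$$
So $e_0$ and $x_0$ are independent given $i_0$. Likewise $e_0$ and $x_1$ are independent given $i_1$. Let $m_i$ be the law of $x_0$ given $i_0=i$, projected to $[0,1]$. Conditioning on $e_0=e$ gives $(g_e)_*m_j=m_i$. ∎

### Examples without (H)

Take the two branches $x^2$ and $\sqrt x$ (compare [Fr]). On $(0,1)$ they are conjugate to the translations $t\mapsto t\pm1$. Walks on long finite segments have entropy tending to $\log 2$. By Proposition 3, $h=\log2$, and an MME would be a stationary simple random walk on $\mathbb R$. So there is no MME.

Next take two disjoint intervals, and place a copy of a map $T$ from each interval to each. Then $X$ is the product of the trajectory space of $T$ with the full $2$-shift. If $T$ is the identity, there are uncountably many ergodic MMEs. If $T$ is an irrational rotation, there are no periodic trajectories and no measure is Bernoulli up to a period. By (M2), neither system is entropy conjugate to a Markov shift.

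## 6. The holomorphic entropy formula

Let $G$ be of type (C). Fix a conformal metric on $S$ with area form $\omega$ of mass $1$. Let $P\subset S$ be a finite set outside which both projections of $G$ are unramified coverings.

Let $G_n\subset S^{n+1}$ be the set of $n$-step trajectories. The projections of $G$ are finite and open, so $G_n$ is an analytic curve without isolated points. Distances on $G_n$ are measured by the maximum over coordinates.

**Lemma 6.** *Let $\mu$ be diffuse and ergodic, and let $\delta>0$. There are $N$, $K$ and a continuous $\phi:G_N\to[0,\infty)$ with $\int\phi\,d\mu<h^+(\mu)+\delta$ and*
$$\sum_{\gamma\in G_n,\ \gamma_0=y}e^{-\Phi(\gamma)}\le K\quad\text{for all }y\text{ and }n.\tag{8}$$
*Here $\Phi(\gamma)$ is the sum of $\phi$ over the $N$-step subtrajectories of $\gamma$.*

*Proof.* Choose $N$ with $H(x_1,\dots,x_N\mid x_0)<N(h^++\delta)$. The fibres of $x_0:G_N\to S$ have at most $D=(d^+)^N$ points, and this map is a $D$-sheeted covering outside a finite set.

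Take finitely many disjoint discs, carrying nearly all of the law of $x_0$, over which the covering is trivial. Over them, the conditional law given $x_0$ is a measurable function with values in the probability vectors of length $D$. Mix it slightly with the uniform vector. Then approximate it in measure by a continuous function that has the same positive lower bound and is uniform outside a compact subset of the discs. Extend by $1/D$.

This gives a continuous $p:G_N\to(0,1]$ with fibre sums at most $1$ and $\int-\log p\,d\mu<N(h^++\delta)$. Put $\phi=-\frac1N\log p$. The proof of (3) gives (8). ∎

*Proof of the formula in Theorem A for type (C).* We apply Gromov's area argument [Gr] to typical trajectories. Take $\phi^\pm$ from Lemma 6 for the two directions of time, with a common $K$, and put $c=\max(h^+,h^-)$. Let $\varepsilon$ be so small that $\phi^\pm$ vary by less than $\delta$ over distance $\varepsilon$.

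By the ergodic theorem, for large $n$ there is $E_n\subset G_n$ of measure at least $\frac12$ on which
$$\Phi^-(x_0,\dots,x_k)+\Phi^+(x_k,\dots,x_n)\le n(c+2\delta)\quad\text{for all }0\le k\le n.$$
On the $\varepsilon$-neighbourhood $E_n'$ of $E_n$ in $G_n$, the same holds with $3\delta$. By (8), each coordinate $x_k$ is at most $K^2e^{n(c+3\delta)}$-to-one on $E_n'$. Hence
$$\operatorname{area}(E_n')=\sum_{k=0}^n\int_{E_n'}x_k^*\omega\le(n+1)K^2e^{n(c+3\delta)}.$$

By Lelong's inequality in product charts, every $\varepsilon$-ball of $G_n$ has area at least some $a(\varepsilon)>0$, independent of $n$. So $E_n$ is covered by $O(ne^{n(c+3\delta)})$ balls of radius $3\varepsilon$. Katok's entropy formula [Ka] gives $h(\mu)\le c+3\delta$. Lemma 1 gives the reverse inequality $h(\mu)\geq c$. ∎

*End of the proof of Theorem A.* Let $\mu$ be diffuse and ergodic, in either class. Let $\mu'$ be the stationary Markov chain with the same law of $(x_0,x_1)$. Suppose, say, that $h(\mu)=h^+(\mu)$. By Lemma 1,
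$$h(\mu')\ge h^+(\mu')=H_\mu(x_1\mid x_0)\ge H_\mu(x_1\mid x_0,x_{-1},\dots)=h(\mu).$$
Equality forces $\mu$ to be Markov, and the two measures give $\varphi$ the same integral. An atomic ergodic measure lies on some $X_z$, where (M4) applies. The classical variational principle completes the proof. ∎

## 7. Proof of Theorem E

Reversing time if necessary, assume $d=d^-\ge d^+$.

### The stationary measure

This construction follows [DS1, DKW]. Put
$$T\varphi(y)=\frac1d\sum_{(x,y)\in G}\varphi(x),$$
counting multiplicities. The operator $T$ fixes constants and is bounded on $C(S)$ and on $W^{1,2}$. It acts on square-integrable $(1,0)$-forms by $T\beta=\frac1d(\pi_1)_*\pi_0^*\beta$, and $\partial T=T\partial$ (see [DKW, §2]). Expanding the square gives
$$\|\pi_0^*\beta-\pi_1^*T\beta\|^2_{L^2(G)}=d^+\|\beta\|^2-d\|T\beta\|^2.$$

So $T$ has norm at most $1$ on forms. Suppose its spectral radius were $1$. Then $d^+=d$, and there would be $\lambda$ with $|\lambda|=1$ and unit forms $\beta_j$ with $T\beta_j-\lambda\beta_j\to0$. The identity gives $\pi_0^*\beta_j-\lambda\pi_1^*\beta_j\to0$. Any weak limit of $i\beta_j\wedge\bar\beta_j$ would then be an invariant probability measure. Hence $\|T^n\|\le C\theta^n$ on forms, for some $\theta<1$.

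For smooth real $\varphi$, put $c_n=\int T^n\varphi\,\omega$. Poincaré's inequality gives $\|T^n\varphi-c_n\|_{W^{1,2}}\le C\theta^n\|\partial\varphi\|$. Applying $T$ gives a similar bound on $|c_{n+1}-c_n|$. So there is a $T$-stationary probability measure $\nu$ with
$$T^n\varphi\to\nu(\varphi)\quad\text{in }L^2(\omega),\qquad\varphi\in C(S).\tag{9}$$
For smooth $\varphi$ it satisfies $|\nu(\varphi)|\le C\|\varphi\|_{W^{1,2}}$. Points have zero $W^{1,2}$-capacity, so $\nu$ has no atoms.

Let $\mu_{\exp}$ be the uniform backward chain with marginal $\nu=\nu_{\exp}$. Almost all its ergodic components are uniform backward chains avoiding $P$, so they have $h^-=\log d$. Since $h^\pm\le\log d^\pm$ for all measures, Theorem A and Lemma 1 give $h=\log d$.

No ergodic MME is balanced. If $h^+=h^-=\log d$, the law of $(x_0,x_1)$ equals both $\frac1d\pi_0^*m$ and $\frac1d\pi_1^*m$, where $m$ is the marginal, so $m$ is invariant.

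Thus every ergodic MME is diffuse. It is either an expanding uniform backward chain or, only when $d^+=d$, a contracting uniform forward chain. An expanding one exists. For parts 1 and 2 it remains, by symmetry, to show that every expanding MME equals $\mu_{\exp}$ and is mixing.

### Inverse branches

The next lemma is a weighted form of Lyubich's construction [Ly]. It makes no assumption on critical orbits.

**Lemma 7.** *Let $\mu$ be an expanding MME. For almost every trajectory there are a disc $B$ around $x_0$ and holomorphic maps $g_n:B\to S\setminus P$ such that*
$$g_0=\mathrm{id},\qquad g_n(x_0)=x_{-n},\qquad(g_{n+1},g_n)\in G,\qquad\operatorname{diam}g_n(B)\to0.$$

*Proof.* Choose $\delta$ with $h^++2\delta<\log d$. Take $\phi$ from Lemma 6, and $\varepsilon$ such that $\phi$ varies by less than $\delta$ over distance $\varepsilon$.

Condition on a typical value $x_0=y$. There are $d^n$ equally likely backward trajectories of length $n$, and none meets $P$. Let $\mathcal T_n$ consist of those with
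$$\Phi(x_{-k},\dots,x_0)\le M+k(h^++\delta)\quad\text{for all }k\le n.$$
Given $\eta>0$, the ergodic theorem provides $M$ such that, with conditional probability above $1-\eta$, the past lies in every $\mathcal T_n$.

Let $B_n$ be the disc of radius $r(1+1/n)$ in a chart centred at $y$. Take $r$ so small that $B_1$ avoids $P$ and has diameter below $\varepsilon$. Call $\gamma\in\mathcal T_n$ *good* if, for $1\le k\le n$, the branch $g_k$ along $\gamma$ is defined on $B_k$, avoids $P$, and has image of diameter at most $\varepsilon/k$.

Each of the $d$ extensions of a good $\gamma$ has a branch $g_{n+1}$ on $B_n$, by lifting through the covering $\pi_1$. For $z\in B_n$, the trajectory $(g_{n+1}(z),\dots,g_0(z))$ satisfies
$$\Phi\le M+n(h^++2\delta)+\max\phi .$$
By uniqueness of lifts, distinct pairs (extension, $z$) give distinct trajectories. So by (8), these maps $g_{n+1}$ together take each value at most
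$$A_n=Ce^{n(h^++2\delta)}$$
times, where $C$ does not depend on $r$. At most $A_n\#P$ of them meet $P$. Their areas, counted with multiplicity, sum to at most $A_n$.

A holomorphic map from a disc of radius $t$ into $S$, with area $a$ below a fixed constant, has derivative at most $C\sqrt a/t$ at the centre [MS, Lemma 4.3.1]. Hence $\operatorname{diam}g_{n+1}(B_{n+1})>\varepsilon/(n+1)$ forces area at least $cn^{-6}$, with $c>0$ independent of $r$.

So the probability of being good at time $n$, and in $\mathcal T_{n+1}$ but not good at time $n+1$, is $O(n^6A_nd^{-n})$, uniformly in $r$. This is summable. Choose $n_0$ so that the sum over $n\ge n_0$ is below $\eta$. Then choose $r$ so that all of $\mathcal T_{n_0}$ is good.

With conditional probability above $1-2\eta$, the past is good at all times, and the conclusion holds on the disc of radius $r$. Since $\eta$ was arbitrary, the lemma follows. ∎

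### Uniqueness and mixing

Let $\mu$ be an expanding MME with marginal $m$, and let $\varphi$ be continuous. For $m$-almost every $y$ and every $\eta>0$, some disc $B\ni y$ satisfies Lemma 7 with conditional probability above $1-\eta$. The branches match these pasts of $y$ injectively with pasts of any $z\in B$. Therefore
$$\limsup_n\ \sup_{z\in B}|T^n\varphi(z)-T^n\varphi(y)|\le2\eta\|\varphi\|_\infty .$$

With (9), this gives $T^n\varphi(y)\to\nu(\varphi)$ for $m$-almost every $y$. Since $m$ is stationary, integration gives $m=\nu$, so $\mu=\mu_{\exp}$. The convergence also holds in $L^2(\nu)$, so the chain is mixing. This proves parts 1 and 2.

### Periodic points

Let $d^+=d^-=d$. The graph of the $n$-th iterate is the cycle $\Gamma_n=(x_0,x_n)_*[G_n]$. Write $\Gamma_n=k_n\Delta+\Gamma_n'$, where the diagonal $\Delta$ is not a component of $\Gamma_n'$. The isolated fixed points are the intersections of $\Gamma_n'$ with $\Delta$.

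A local branch of $\Gamma'_n$ at $(y,y)$ is *repelling* if it has the form $x_0=g(x_n)$ with $|g'(y)|<1$. It is *attracting* if it has the form $x_n=g(x_0)$ with $|g'(y)|<1$. Each such branch, counted with its multiplicity in the cycle, contributes $\delta_y$ to $\mathrm{Rep}_n$ or $\mathrm{Att}_n$.

The iterate acts on holomorphic $1$-forms by $d^nT^n$, so the Lefschetz formula gives
$$\Gamma_n\cdot\Delta=2d^n+O(\theta^nd^n).$$
For continuous $\varphi\ge0$ we have $T^n\varphi\ge k_nd^{-n}\varphi$. Since $\nu$ has no atoms, (9) forces $k_n=o(d^n)$. Hence
$$\Gamma_n'\cdot\Delta=(2+o(1))d^n.\tag{10}$$

For the lower bound we use mixing, as in [BD]. Given $\eta>0$, choose $r>0$ so that the set $A$ of trajectories satisfying Lemma 7 on $B(x_0,r)$ has $\mu_{\exp}(A)>1-\eta$. Let $B$ be a disc of diameter less than $r$ with $\nu(B)>0$, and put $A_B=A\cap\{x_0\in B\}$. For compact $B'\subset B$, mixing gives
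$$\mu_{\exp}(A_B\cap\{x_{-n}\in B'\})\to\mu_{\exp}(A_B)\,\nu(B').$$

Apart from a set of measure $o(1)$, these trajectories have $g_n(B)\Subset B$. Each tuple of branches $(g_1,\dots,g_n)$ on $B$ accounts for measure $\nu(B)d^{-n}$. Letting $B'$ exhaust $B$, we find at least $(\mu_{\exp}(A_B)-o(1))d^n$ tuples with $g_n(B)\Subset B$.

By the Schwarz lemma, each such $g_n$ has a fixed point in $B$ at which $|g_n'|<1$. Distinct tuples are distinct branches of $G_n$, so they contribute separately to $\mathrm{Rep}_n$.

By the Vitali–Besicovitch theorem, any open $U\subset S$ is, up to a $\nu$-null set, a disjoint union of such discs. Summing over them and letting $\eta\to0$ gives
$$\liminf_nd^{-n}\mathrm{Rep}_n(U)\ge\nu_{\exp}(U).$$
Reversing time gives the same inequality for $\mathrm{Att}_n$ and $\nu_{\rm con}$. By (10), the two normalized masses sum to at most $2+o(1)$. So each tends to $1$, and both sequences converge weakly to the stated limits. ∎
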